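# Freiman's 2^d theorem with polynomial bounds, and a dimension-free discrete Brunn–Minkowski inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\subset\mathbb R^d$ be finite with $|A+A|\le K|A|$. We prove that $A$ is covered by $C_\varepsilon K^{C\log(1/\varepsilon)}$ translates of a subspace of dimension at most $(1+\varepsilon)\log_2K$. The dimension is asymptotically optimal, and the exponent is optimal up to the value of $C$. We also obtain Brunn–Minkowski and entropy power inequalities for finite sets, with errors that are uniform in the dimension. The method gives a short direct proof of the weak polynomial Freiman–Ruzsa theorem over $\mathbb Z$, with density $K^{-1-\varepsilon}$.

## 1. Introduction

Sets are finite and nonempty, and a *flat* is an affine subspace. For a linear subspace $W$, we write $A/W$ for the image of $A$ in $\mathbb R^d/W$, and similarly for measures and random variables. Thus $|A/W|$ is the number of translates of $W$ needed to cover $A$. Logarithms are natural, $H$ is Shannon entropy, and $c,C$ are positive absolute constants. **No constant in our results depends on $d$.**

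The Brunn–Minkowski inequality gives $\operatorname{vol}(A+B)\ge2^d\sqrt{\operatorname{vol}A\,\operatorname{vol}B}$ for compact sets. We ask how much of this survives for finite sets when $d$ is large.

### Previous results

**Subsets of cubes.** For $A,B\subset\{0,\dots,m-1\}^d$,
$$|A+B|\ge(|A||B|)^{\log(2m-1)/(2\log m)}.$$
This was suggested in [3], proved for $m=3$ by Becker, Ivanisvili, Krachun and Madrid [1], and proved in general by Gonçalves and Radchenko [7]. Matolcsi, Ruzsa, Shakan and Zhelezov [15] proved $|A+B+V|\ge|V|\sqrt{|A||B|}$ for $V\subset\{0,1\}^d$. These proofs use induction on coordinates. The *log-span conjecture* of [15] predicts that the last inequality needs only $|V\cap F|\le2^{\dim F}$ for all flats $F$.

**Arbitrary sets, sharp dimension.** By Freiman's $2^d$ theorem (see Bilu [2]), a set with $|A+A|\le K|A|$ is covered by $O_{K,\varepsilon}(1)$ translates of a subspace of dimension at most $\log_2K+\varepsilon$. Green and Tao [10] obtained the bound $\exp(CK^3\log^3K)\varepsilon^{-CK}$. Van Hintum, Keevash and Tiba [12] proved $|A+B|^{1/d}\ge|A|^{1/d}+(1-\varepsilon)|B|^{1/d}$ when $B$ is not covered by $n(d,\varepsilon)$ parallel hyperplanes.

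**Arbitrary sets, polynomial bounds.** Gowers, Green, Manners and Tao [8] proved the weak polynomial Freiman–Ruzsa (PFR) conjecture: some flat of dimension at most $C\log K$ contains $K^{-C}|A|$ points of $A$. Their proof passes through Marton's conjecture in $\mathbb F_2^n$, by a reduction from [9], and loses large constants in both places. For covering by convex progressions, the best bound is Raghavan's $\exp(C_\varepsilon\log^{1+\varepsilon}2K)$ [16], improving on Sanders [18].

### New results

The main theorem gives the Brunn–Minkowski constant $2$ and polynomial bounds at the same time.

**Theorem 1.** *Let $0<\varepsilon\le1/2$.*

*(a) If $A,B\subset\mathbb R^d$ and $|A+B|\le K\sqrt{|A||B|}$, there is a subspace $W$ with*
$$\dim W\le(1+\varepsilon)\log_2K,\qquad |A/W|\,|B/W|\le C_\varepsilon K^{C\log(1/\varepsilon)}.$$

*(b) If $\varepsilon$ is small enough, there are arbitrarily large $K$ and sets $A$ with $|A+A|\le K|A|$ such that $|A/W|\ge K^{c\log(1/\varepsilon)}$ whenever $\dim W\le(1+\varepsilon)\log_2K$.*

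Large cubes show that the dimension cannot be taken below $\log_2K$. Part (b) shows that polynomial bounds are impossible with dimension $(1+o(1))\log_2K$.

**Theorem 2.** *For every $\varepsilon>0$ there is $m$, independent of $d$, with the following property. If $B\subset\mathbb R^d$ satisfies $|B/W|\ge m^{\operatorname{codim}W}$ for all subspaces $W$, then for every $A\subset\mathbb R^d$,*
$$|A+B|^{1/d}\ge(1-\varepsilon)\big(|A|^{1/d}+|B|^{1/d}\big).$$

Call a set *$m$-sparse* if it has at most $m^{\dim F}$ points on each flat $F$. Every subset of $\{0,\dots,m-1\}^d$ is $m$-sparse. For large $m$, this property alone gives the cube inequalities with asymptotically sharp exponents.

**Corollary 3.** *Here $o(1)$ depends only on $m$ and tends to $0$ as $m\to\infty$.*

*(a) If $A,B$ are $m$-sparse, then $|A+B|\ge(|A||B|)^{\frac12+(1-o(1))\frac{\log2}{2\log m}}$.*

*(b) If $V$ is $m$-sparse and $A,B$ are arbitrary, then $|A+B+V|\ge|V|^{(1-o(1))\frac{\log2}{\log m}}\sqrt{|A||B|}$.*

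*(c) If $V$ is $2$-sparse and $A,B$ are arbitrary, then $|A+B+V|\ge|V|^{1/4}\sqrt{|A||B|}$.*

One can instead optimize the density in weak PFR.

**Theorem 4.** *Let $A\subset\mathbb R^d$ satisfy $|A+A|\le K|A|$, and let $\varepsilon>0$. Some flat of dimension at most $8(1+1/\varepsilon)^2\log K$ contains at least $K^{-1-\varepsilon}|A|$ points of $A$. Also, some flat of dimension at most $8\log_2K$ contains at least $K^{-3}|A|$ points of $A$.*

Simplices show that the exponent cannot be below $1$. A related near-optimal statement in $\mathbb F_2^n$ is due to Cohen [5]. There the best known dependence on $\varepsilon$ is exponential [22].

For independent finitely supported $X,Y$, put
$$\sigma(X,Y)=H(X+Y)-\tfrac12H(X)-\tfrac12H(Y).$$
Since $H(X+Y)\ge\max(H(X),H(Y))$, we have $\sigma\ge\frac12|H(X)-H(Y)|$.

**Theorem 5.** *Let $X,Y$ be independent and finitely supported in $\mathbb R^d$, let $\sigma=\sigma(X,Y)$, and let $0<\varepsilon\le1$. There is a subspace $W$ with*
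$$\tfrac{\log2}{2}\dim W\le(1+\varepsilon)\sigma,\qquad H(X/W)+H(Y/W)\le216\,\sigma\log(1+1/\varepsilon).$$

The constant $\frac12\log2$ is that of the entropy power inequality. For $d=1$ and i.i.d. variables, this gives Tao's inequality [21] in the form $H(X+Y)\ge H(X)+\frac12\log2-Ce^{-cH(X)}$.

We do not prove the full PFR conjecture over $\mathbb Z$, which concerns progressions. Nor do we prove the exact log-span conjecture, which asks for exponent $1$ in Corollary 3(c).

### Method

The gain of $\log2$ per dimension comes in two halves.

The first half comes from correlating the summands through a common random linear tilt. We use the isotropic step of Eldan's stochastic localization [6], in the linear-tilt form of [4]. We apply the step only once, at a minimizer of a penalized functional, in the spirit of [8].

The second half is Theorem 5. We choose a Gaussian scale variationally and show that both variables look continuous at that scale. The key is a strengthening of Stam's inequality [20] by overlapping noises, related to the variance-drop argument of [14].

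The example for Theorem 1(b) uses random lattices, as does the counterexample of Lovett and Regev [13].

## 2. Random linear tilts

Fix $A_1,\dots,A_n\subset\mathbb R^d$. Let $\mathcal P$ be the compact set of tuples $\mu=(\mu_1,\dots,\mu_n)$, where $\mu_i$ is a probability measure on $A_i$. Put
$$D_i=\log|A_i|-H(\mu_i)\ge0,\qquad \Sigma(\mu)=\sum_i\operatorname{Cov}(\mu_i),\qquad r(\mu)=\operatorname{rank}\Sigma(\mu).$$
The support of $\mu_i$ lies in a translate of the range of $\Sigma(\mu)$ and has at least $e^{-D_i}|A_i|$ points.

For $\rho\ge1$, let $H_\rho(\mu)$ be the maximum of $H(S)$, where $S=X_1+\dots+X_n$, over all couplings of $X_i\sim\mu_i$ such that
$$\operatorname{Cov}(S)\preceq\rho\,\Sigma(\mu).$$
Here $\preceq$ is the positive semidefinite order. The quantity $H_\rho$ is nondecreasing in $\rho$. The independent coupling is always admissible, so
$$H(\mu_1*\dots*\mu_n)\le H_\rho(\mu)\le\log|A_1+\dots+A_n|.\tag{1}$$

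**Lemma 6.** *The functions $r(\mu)$ and $H_\rho(\mu)$ are lower semicontinuous in $(\rho,\mu)$.*

*Proof.* This is clear for the rank. Let $\pi$ be an optimal coupling for $(\rho,\mu)$, fix $0<\lambda<1$, and let $(\rho',\mu')\to(\rho,\mu)$. Then $\mu_i'\ge(1-o(1))\mu_i$, and hence $\Sigma(\mu')\succeq(1-o(1))\Sigma(\mu)$. Eventually
$$\pi'=\textstyle\bigotimes_i\mu_i'+\lambda\big(\pi-\bigotimes_i\mu_i\big)$$
is nonnegative, and so is a coupling of the $\mu'_i$. Under $\pi'$, eventually,
$$\operatorname{Cov}S=\Sigma(\mu')+\lambda\big(\operatorname{Cov}_\pi S-\Sigma(\mu)\big)\preceq\Sigma(\mu')+\lambda(\rho-1)\Sigma(\mu)\preceq\rho'\Sigma(\mu').$$
Pass to the limit and then let $\lambda\to1$. ∎

**The splitting step.** Fix $\mu$ and $1<\rho<n$, and let $r=r(\mu)$. Translate the sets and apply a common invertible linear map so that the $\mu_i$ are centred and supported in $\mathbb R^r$, with covariances $\Sigma_i$ satisfying $\sum\Sigma_i=\mathrm{Id}$. Put
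$$T=\sum_i(\Sigma_i-\mathrm{Id}/n)^2=\sum_i\Sigma_i^2-\mathrm{Id}/n\succeq0.$$

Let $\xi=(\xi_1,\dots,\xi_n)$ be random, with each $\xi_i$ uniform on $\{\pm1\}^r$. The $\xi_i$ may be dependent. For small $t>0$ define $\mu^\xi$ and $\rho'$ by
$$\mu_i^\xi(x)=(1+t\langle\xi_i,x\rangle)\mu_i(x),\qquad n-\rho=(1-t^2/n)(n-\rho').$$
Then $\mu_i^\xi$ is a probability measure with the same support as $\mu_i$, and $\mathbb E\mu_i^\xi=\mu_i$. Also $1<\rho'<\rho$ and $\rho-\rho'=t^2(1-\rho/n)+O(t^4)$. Taylor expansion gives
$$D_i(\mu^\xi)=D_i(\mu)+t\langle g_i,\xi_i\rangle+\tfrac{t^2}2\langle\xi_i,\Sigma_i\xi_i\rangle+O(t^3),\tag{2}$$
where $g_i=\sum_x x\,\mu_i(x)\log\mu_i(x)$. Implied constants in expansions in $t$ may depend on everything except $t$.

**Lemma 7.** *Let $\zeta=\sum_i\Sigma_i\xi_i$ and $N=\mathbb E\zeta\zeta^{\mathsf T}$. If $N\preceq\mathrm{Id}+T$, then*
$$H_\rho(\mu)\ge\mathbb E\,H_{\rho'}(\mu^\xi)+\frac{t^2}{2\rho}\operatorname{tr}N-O(t^3).$$

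*Proof.* Sample $\xi$, and then sample from an optimal coupling for $(\rho',\mu^\xi)$. This gives a coupling of the $\mu_i$. The mean of $\mu_i^\xi$ is $t\Sigma_i\xi_i$. Therefore
$$\mathbb E[S\mid\xi]=t\zeta,\qquad \mathbb E\,\Sigma(\mu^\xi)=\mathrm{Id}-t^2\sum_i\Sigma_i^2.$$
By the law of total covariance,
$$\operatorname{Cov}S\preceq\rho'(1-t^2/n)\mathrm{Id}+t^2(N-\rho'T)\preceq\rho\,\mathrm{Id}.$$
So the coupling is admissible, and $H_\rho(\mu)\ge H(S)=\mathbb EH_{\rho'}(\mu^\xi)+I(S;\xi)$.

Since $S$ is centred and bounded, $\log\mathbb Ee^{\langle y,S\rangle}\le\frac\rho2|y|^2+O(|y|^3)$. Apply the variational bound $D(P\|P')\ge\mathbb E_Pf-\log\mathbb E_{P'}e^f$, where $P$ is the law of $S$ given $\xi$, $P'$ is the law of $S$, and $f(s)=\langle t\zeta/\rho,s\rangle$. Averaging over $\xi$ gives
$$I(S;\xi)\ge\frac{t^2}{2\rho}\mathbb E|\zeta|^2-O(t^3).\qquad∎$$

**Proposition 8.** *For $1/n<\theta<1$ there is $\mu\in\mathcal P$ with*
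$$\log|A_1+\dots+A_n|\ge H(\mu_1*\dots*\mu_n)+\theta\sum_iD_i+c_n(\theta)\,r(\mu),$$
*where*
$$c_n(\theta)=\frac12\log\frac1\theta-\frac{n\theta-1}2\log\frac{n-1}{n-1/\theta}.$$

*Proof.* Let
$$a(\rho)=\frac12\int_\rho^{1/\theta}\frac{1/s-\theta}{1-s/n}\,ds,$$
so that $a(1)=c_n(\theta)$. Fix $\eta>0$. By Lemma 6,
$$\Phi(\rho,\mu)=H_\rho(\mu)+\theta\sum_iD_i+a(\rho)r(\mu)+\eta\rho$$
attains its minimum on $[1,1/\theta]\times\mathcal P$.

Suppose that $\rho>1$ at a minimizer. Split with $\xi_1=\dots=\xi_n$, so that $N=\mathrm{Id}$. The rank is unchanged. By Lemma 7 and (2),
$$\mathbb E\Phi(\rho',\mu^\xi)-\Phi(\rho,\mu)\le t^2\Big[-\frac r{2\rho}+\frac{\theta r}2+\frac r2\Big(\frac1\rho-\theta\Big)-\eta\Big(1-\frac\rho n\Big)\Big]+O(t^3).$$
The bracket equals $-\eta(1-\rho/n)<0$, contradicting minimality.

Hence $\rho=1$. Compare the minimum with the value of $\Phi$ at $\rho=1/\theta$ and uniform measures, using (1). This proves the claim with an additive error $\eta/\theta$. The right side of the claim is lower semicontinuous on $\mathcal P$, so we may let $\eta\to0$. ∎

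For two sets $A,B$ with $|A+B|\le K\sqrt{|A||B|}$, take $\theta=(1+\delta)/2$ with $0<\delta<1$. Write $\sigma(\mu)$ for $\sigma$ of independent variables with laws $\mu_1,\mu_2$. We obtain $\mu$ with
$$\log K\ge\sigma(\mu)+\frac\delta2(D_1+D_2)+b(\delta)\,r(\mu),\tag{3}$$
where $2b(\delta)=(1+\delta)\log\frac2{1+\delta}+\delta\log\delta$. Note that $b(\delta)\to\frac12\log2$ as $\delta\to0$.

**Proof of Theorem 4.** We have $b(1)=b'(1)=0$ and $b''(\delta)=\frac1{2\delta(1+\delta)}\ge\frac14$. Thus $b(\delta)\ge(1-\delta)^2/8$.

Take $B=A$ in (3). Some $D_i$ is at most $\delta^{-1}\log K$. The support of that $\mu_i$ has at least $K^{-1/\delta}|A|$ points and dimension at most $(\log K)/b(\delta)$. Take $\delta=1/(1+\varepsilon)$ for the first assertion. For the second take $\delta=1/3$, where $b(1/3)=0.0872\ldots>\frac18\log2$. ∎

**Proof of Corollary 3(c).** Apply Proposition 8 to $A,B,V$ with $\theta=1/2$, where $c_3(1/2)=\frac14\log2$. Use $H(\mu_1*\mu_2*\mu_3)\ge\frac12H(\mu_1)+\frac12H(\mu_2)$. Sparseness gives $H(\mu_3)\le r\log2$. Hence
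$$\log\frac{|A+B+V|}{\sqrt{|A||B|}}\ge\tfrac12D_3+\tfrac14H(\mu_3)\ge\tfrac14\log|V|.\qquad∎$$

## 3. A Gaussian scale, and the proof of Theorem 5

Let $X,Y$ be independent and finitely supported, $S=X+Y$ and $\sigma=\sigma(X,Y)$. If $\sigma=0$, then $S$ is independent of each summand. Both summands are then constant, and Theorem 5 holds with $W=0$. So assume $\sigma>0$.

A *channel* is a pair $(W,Q)$, where $W$ is a subspace and $Q\succeq0$ is an operator on $W$. Its output on a finitely supported variable $Z$ is
$$O_Z=\big(Z/W,\ Q^{1/2}P_WZ+G\big).$$
Here $P_W$ is orthogonal projection and $G$ is an independent standard Gaussian in $W$. Suppressing $W$ from the notation, define
$$I_Z(Q)=I(Z;O_Z),\qquad M_Z(Q)=\mathbb E\operatorname{Cov}(P_WZ\mid O_Z),$$
$$J_Z(Q)=\operatorname{Cov}\big(\mathbb E[G\mid O_Z]\big)=\mathrm{Id}-Q^{1/2}M_Z(Q)Q^{1/2}.$$
These are continuous in $Q$, and $I_Z(Q)\ge I_Z(0)=H(Z/W)$. The matrix $J_Z$ is the Fisher information matrix of $Q^{1/2}P_WZ+G$ given $Z/W$. Without a subscript, $I,M,J$ denote the averages of these quantities over $Z=X$ and $Z=Y$.

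We use three standard facts.

**(G1)** For $P\succeq0$, the right derivative of $t\mapsto I_Z(Q+tP)$ at $0$ is $\frac12\operatorname{tr}(PM_Z(Q))$. This is the I-MMSE formula [11], applied conditionally on $O_Z$, since adding $tP$ amounts to an extra independent observation. In particular,
$$t\frac d{dt}I_Z(tQ)=\tfrac12\operatorname{tr}\big(\mathrm{Id}-J_Z(tQ)\big).$$

**(G2)** For $Q\succ0$ and $0<t\le1$, we have $tJ_Z(tQ)\preceq J_Z(Q)$. Indeed, adding independent noise decreases Fisher information.

**(G3)** We have $J_S(Q)\preceq J(Q)$ and $I_S(Q)-I(Q)\le\sigma$. Indeed, conditioning further on $Y$ gives $M_S\succeq M_X$ and $H(S\mid O_S)\ge H(X\mid O_X)$. The same holds with $X$ and $Y$ exchanged.

The next lemma is the main point of this section.

**Lemma 9.** *For every channel, with $M=M(Q)$,*
$$\tfrac12M_S(\tfrac12Q)\succeq M,\qquad \tfrac35M_S(\tfrac35Q)\succeq M+\tfrac2{27}(M-MQM).$$

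*Proof.* By continuity assume $Q\succ0$. By a linear change of variables assume $Q=\mathrm{Id}$. Observing $O_Z$ is then equivalent to observing $Z+G$.

Fix $0\le\tau<1$ and put $s=2-\tau$. Take independent centred Gaussians $G_0,G_1,G_2$ in $W$, independent of $X,Y$, with covariances $\tau\mathrm{Id}$, $(1-\tau)\mathrm{Id}$, $(1-\tau)\mathrm{Id}$. Set
$$G_X=G_0+G_1,\qquad G_Y=G_0+G_2,\qquad G_S=G_0+G_1+G_2.$$
For $Z\in\{X,Y,S\}$ let $R_Z=G_Z-\mathbb E[G_Z\mid Z+G_Z]$. Then
$$\operatorname{Cov}R_S=M_S(\mathrm{Id}/s),\qquad \operatorname{Cov}R_X=\mathbb ER_XG_X^{\mathsf T}=M_X.$$
It follows that $e_X=R_X-M_XG_X$ is centred, is uncorrelated with $G_X$ and $G_S$, and has covariance $M_X-M_X^2$. Define $e_Y$ in the same way.

For $w\in W$, put $f_X(G_X)=\mathbb E[\langle w,e_X\rangle\mid G_X]$, and define $f_Y$ likewise. These functions have no Hermite components of degree $0$ or $1$. The Gaussians $G_X,G_Y$ have correlation $\tau$, and $X,Y$ are independent. Therefore
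$$\mathbb E\langle w,e_X\rangle\langle w,e_Y\rangle=\mathbb Ef_X(G_X)f_Y(G_Y)\le\tau^2\|f_X\|_2\|f_Y\|_2.$$
Since $M_X^2+M_Y^2\succeq2M^2$, we obtain
$$\operatorname{Cov}(e_X+e_Y)\preceq2(1+\tau^2)(M-M^2).\tag{4}$$

Now let
$$U=e_X+e_Y+\tfrac2sMG_S=R_X+R_Y-M_X(G_X-G_S/s)-M_Y(G_Y-G_S/s).$$
Each term in the last expression has conditional mean zero given $S+G_S$. For $R_X$, this holds even given $(X+G_X,Y,G_2)$. The vector $G_X-G_S/s$ is independent of $(X,Y,G_S)$. The other two terms are symmetric to these.

Consequently $\mathbb ER_SU^{\mathsf T}=\mathbb EG_SU^{\mathsf T}=2M$. By (4),
$$\operatorname{Cov}U\preceq\tfrac4sM^2+2(1+\tau^2)(M-M^2).$$
Expanding $\operatorname{Cov}(R_S-\frac s2U)\succeq0$ gives
$$\tfrac1sM_S(\mathrm{Id}/s)\succeq M+\Big(1-\frac{s(1+\tau^2)}2\Big)(M-M^2).$$
Take $\tau=0$ and $\tau=1/3$. ∎

Integrate the first inequality along the ray $tQ$, using (G1) and $I_S(0)\ge I(0)$. This gives
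$$I_S(Q/2)\ge I(Q).\tag{5}$$
Define $\Delta(Q)=I_S(\frac35Q)-I(Q)$. By (5), (G3) and the monotonicity of $I_S$, we have $0\le\Delta\le\sigma$.

**Proposition 10.** *Let $\eta:[0,1]\to(0,1)$ be continuous. There is a channel $(W,Q)$ with $Q\succ0$ and*
$$I(Q)\le\frac{27\sigma}2\int_0^1\frac{dy}{\eta(y)},\qquad J(Q)\preceq\eta\big(\Delta(Q)/\sigma\big)\,\mathrm{Id}.$$

*Proof.* We maximize, over all channels, the bounded functional
$$\mathcal F(W,Q)=\frac{27\sigma}2\int_0^{\Delta(Q)/\sigma}\frac{dy}{\eta(y)}-I(Q).$$

*Existence of a maximizer.* Let $\mathcal D=\operatorname{supp}S-\operatorname{supp}S$. This finite set contains the difference sets of $\operatorname{supp}X$ and $\operatorname{supp}Y$. For a channel, put $q(v)=\langle v,Qv\rangle$ if $v\in W$, and $q(v)=\infty$ otherwise.

Take a maximizing sequence, and pass to a subsequence along which $q_j(v)$ converges in $[0,\infty]$ for every $v\in\mathcal D$. Let $W$ be the span of those $v$ with a finite limit. The forms $q_j|_W$ are eventually bounded, so we may assume that they converge to a form with operator $Q$. For $v\in\mathcal D\setminus W$ we have $q_j(v)\to\infty$.

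If $Z$ has law $p$, Bayes' formula gives, for any channel,
$$H(Z\mid O_Z)=\sum_zp(z)\,\mathbb E\log\sum_{z'}\frac{p(z')}{p(z)}L(z'-z),$$
where $L(v)=\exp(\langle G,Q^{1/2}v\rangle-q(v)/2)$ if $q(v)<\infty$, and $L(v)=0$ otherwise. For $Z\in\{X,Y,S\}$, the inner sums along our sequence converge in law to those of $(W,Q)$. They are at least $1$ and have bounded expectations, so their logarithms are uniformly integrable. Thus $I_Z$ converges. The same applies with $\frac35Q_j$ in place of $Q_j$. Hence $(W,Q)$ is a maximizer.

*Consequences of maximality.* Since $\mathcal F(\mathbb R^d,0)=0$, the bound on $I(Q)$ follows.

Write $\eta=\eta(\Delta(Q)/\sigma)$. Perturb $Q$ to $Q+tP$ for arbitrary $P\succeq0$. By (G1),
$$\tfrac35M_S(\tfrac35Q)-M\preceq\tfrac2{27}\eta M.\tag{6}$$
The matrix $M_S(\frac35Q)$ is positive definite on $W$. This is because $W$ is spanned by $\mathcal D\cap W$, and the posterior of $S$ charges every point of $\operatorname{supp}S$ in the observed coset. Therefore (6) implies $M\succ0$.

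Lemma 9 and (6) now give $MQM\succeq(1-\eta)M$, that is, $Q\succeq(1-\eta)M^{-1}$. Hence $Q\succ0$ and $Q^{1/2}MQ^{1/2}\succeq(1-\eta)\mathrm{Id}$. ∎

**Proof of Theorem 5.** Let $\alpha=\log_2(6/5)$, and apply Proposition 10 with $\eta(y)=(\varepsilon+|y-\alpha|)/4$. Then
$$H(X/W)+H(Y/W)\le2I(Q)\le216\,\sigma\log(1+1/\varepsilon).$$

Put $k=\dim W$, $x=\Delta(Q)/\sigma$, $z=|x-\alpha|<1$ and $\eta=\eta(x)$. By (G2) and (G3), $J_S(tQ)\preceq J(tQ)\preceq2\eta\,\mathrm{Id}$ for $\frac12\le t\le1$. Using (5) in the first line, (G3) in the second, and (G1) in both,
$$\Delta\ge I_S(\tfrac35Q)-I_S(\tfrac12Q)\ge\tfrac k2(1-2\eta)\log\tfrac65,$$
$$\sigma-\Delta\ge I(Q)-I(\tfrac35Q)\ge\tfrac k2(1-2\eta)\log\tfrac53.$$
Hence
$$\frac{k\log2}{2\sigma}(1-2\eta)\le\min\Big(\frac x\alpha,\frac{1-x}{1-\alpha}\Big)\le1-z.$$
Finally,
$$1-2\eta=1-\tfrac\varepsilon2-\tfrac z2\ge(1-z)(1-\tfrac\varepsilon2)\ge\frac{1-z}{1+\varepsilon}.$$
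This gives $\frac k2\log2\le(1+\varepsilon)\sigma$. ∎

## 4. Proof of Theorem 1(a)

Return to the notation of Section 2, with $A_1=A$, $A_2=B$ and $|A+B|\le K\sqrt{|A||B|}$. For any $\mu\in\mathcal P$ and any subspace $W$,
$$|A/W|\,|B/W|\le K^2\exp\big(D_1+D_2+H(\mu_1/W)+H(\mu_2/W)\big).\tag{7}$$
Indeed, some coset of $W$ contains a set $A'\subset A$ with $\log|A'|\ge H(\mu_1)-H(\mu_1/W)$, and $|A+B|\ge|A'|\,|B/W|$. Multiply this by the symmetric inequality.

Combining (3), (7) and Theorem 5 already gives a polynomial bound. To reach the exponent $C\log(1/\varepsilon)$, we use an exponential penalty in place of the linear one.

**Proposition 11.** *Let $0<\varepsilon\le1/2$ and $k>0$ satisfy*
$$k\log2>\log K+2\varepsilon k+\log(1/\varepsilon).$$
*Then some $\mu\in\mathcal P$ has $D_1+D_2\le(200\log(1/\varepsilon)+16)k$ and*
$$r(\mu)\le k\qquad\text{or}\qquad\sigma(\mu)\le\tfrac k2\log2.\tag{8}$$

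*Proof.* Define
$$\phi(D_1,D_2)=\exp\Big(\frac{D_1+D_2}{100k}-\frac{(D_1-D_2)^2}{100k^2}\Big).$$
On the strip $|D_1-D_2|\le4k$ we have $|\partial_i\log\phi|\le\frac9{100k}$ and $\partial_i^2\log\phi=-\frac1{50k^2}$. Thus on this strip
$$\partial_i\phi\le\phi/k,\qquad\partial_i^2\phi\le0\qquad(i=1,2).\tag{9}$$

Put $p=\varepsilon^2k\,\phi/(2-\rho)$. Using Lemma 6, minimize
$$\Phi(\rho,\mu)=\Big[H_\rho(\mu)-\tfrac12H(\mu_1)-\tfrac12H(\mu_2)\Big]+\frac k2\log\frac2\rho+p+\log\frac1{2-\rho}$$
over $1\le\rho\le2-\varepsilon$ and $|D_1-D_2|\le4k$. All four terms are nonnegative. Evaluating at $\rho=2-\varepsilon$ and uniform measures shows that the minimum is less than $k\log2$.

Fix a minimizer. Since $p<k$, we have $\phi<\varepsilon^{-2}$, which gives the bound on $D_1+D_2$. The first term of $\Phi$ is at least
$$\sigma(\mu)\ge\tfrac12|H(\mu_1)-H(\mu_2)|\ge\tfrac12|D_1-D_2|-\log K,$$
because $\big|\log|A|-\log|B|\big|\le2\log K$. As $\log K<k$, it follows that $|D_1-D_2|<4k$.

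If $\rho=1$, then $\sigma(\mu)<\frac k2\log2$, so (8) holds. It remains to exclude the case $\rho>1$ and $r=r(\mu)>k$.

Put $\gamma=\frac1\rho-\frac12$. Decreasing $\rho$ does not increase $H_\rho$. By minimality, the $\rho$-derivative of the last three terms of $\Phi$ is therefore nonpositive:
$$-\frac k{2\rho}+\frac{p+1}{2-\rho}\le0.$$
In particular $p\le k\gamma$.

Now perform the splitting step. Rotate coordinates so that the vector $g_1$ in (2) lies on the first axis, and let $\Pi$ be the projection onto that axis. Obtain $\xi_2$ from $\xi_1$ by resampling its first coordinate independently. Then
$$\mathbb E\langle g_1,\xi_1\rangle\langle g_2,\xi_2\rangle=0.\tag{10}$$
Write $\Sigma_1=\frac12\mathrm{Id}+U$ and $\Sigma_2=\frac12\mathrm{Id}-U$. Then $T=2U^2$ and $\zeta=\frac12(\xi_1+\xi_2)+U(\xi_1-\xi_2)$. So
$$N=\mathrm{Id}-\tfrac12\Pi+2U\Pi U\preceq\mathrm{Id}+T,\qquad\operatorname{tr}N\ge r-\tfrac12.$$

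Pass from $(\rho,\mu)$ to $(\rho',\mu^\xi)$, which remains in the domain for small $t$. In units of $t^2/2$, and up to $O(t)$, the expected changes of the four terms of $\Phi$ are at most
$$-r\gamma+\frac1{2\rho},\qquad k\gamma,\qquad p\Big(\frac rk-1\Big),\qquad-1.$$
The first bound follows from Lemma 7 and (2). The second and fourth follow from $2-\rho=(1-t^2/2)(2-\rho')$. For the third, (2), (9) and (10) show that $\phi$ increases in expectation by at most $\frac{t^2}2\phi\,r/k+O(t^3)$, while $1/(2-\rho)$ is multiplied by $1-t^2/2$.

The sum of the four bounds is
$$-(r-k)\Big(\gamma-\frac pk\Big)+\frac1{2\rho}-1\le-\frac12.$$
This contradicts minimality. ∎

**Proof of Theorem 1(a).** It suffices to take $\varepsilon\le1/100$ and obtain dimension at most $(1+7\varepsilon)\log_2K$. Let $k=(1+5\varepsilon)\log_2K$. We first find $\mu$ satisfying (8), with
$$D_1+D_2\le Ck\log(1/\varepsilon)+O_\varepsilon(1).$$

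If $\log K\ge\varepsilon^{-1}\log(1/\varepsilon)$, Proposition 11 applies. Otherwise use (3), with $\delta=\delta(\varepsilon)$ chosen so that $b(\delta)\ge\frac{1-\varepsilon}2\log2$. Then $D_1+D_2=O_\varepsilon(1)$ and
$$\log K\ge(1-\varepsilon)\log2\cdot\min\big(r(\mu),\,2\sigma(\mu)/\log2\big),$$
which implies (8).

If $r(\mu)\le k$, let $W$ be the range of $\Sigma(\mu)$, so that $H(\mu_i/W)=0$. Otherwise apply Theorem 5 to $\mu_1,\mu_2$. In either case
$$\dim W\le(1+\varepsilon)k,\qquad H(\mu_1/W)+H(\mu_2/W)\le Ck\log(1/\varepsilon).$$
Now apply (7). ∎

## 5. Proof of Theorem 1(b)

We use two published results.

* **Shapira–Weiss** [19, Proposition 3]. There is a constant $C_1$ such that, for large $d$, some lattice $\Lambda\subset\mathbb R^d$ of covolume $1$ has the following property. Every subgroup of rank $j$, with $1\le j<d$, has covolume at least $(d/C_1)^{j(d-j)/(2d)}$ in its span.
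* **Regev–Stephens-Davidowitz** [17]. If every sublattice of a lattice $L$ of rank at most $d$ has covolume at least $1$, then $\sum_{v\in L}e^{-\pi t^2|v|^2}\le3/2$ for $t=10(\log d+2)$.

Fix $R\ge2$ and let $d\to\infty$. Let $\mathcal B$ be the centred Euclidean ball of volume $R^d$. Its radius $\varrho$ is at most $CR\sqrt d$. Take $x$ uniform in $\mathbb R^d/\Lambda$ and put $A=(\Lambda+x)\cap\mathcal B$.

Nonzero vectors of $\Lambda$ have length at least $c\sqrt d$. By the parallelogram law, distinct $a,a'\in A$ satisfy $|a+a'|^2\le4\varrho^2-c^2d$. Hence
$$a+a'\in(\Lambda+2x)\cap2^{1-2\varepsilon}\mathcal B,\qquad\varepsilon=c_0R^{-2},$$
for a small absolute constant $c_0$. Since $2x$ is also uniform,
$$\mathbb E|A|=R^d,\qquad\mathbb E|A+A|\le(1+2^{(1-2\varepsilon)d})R^d.$$
Put $K=4\cdot2^{(1-2\varepsilon)d}$. Then $\mathbb E\big[|A|-|A+A|/K\big]\ge R^d/2$. So some $x$ gives both $|A|\ge R^d/2$ and $|A+A|\le K|A|$.

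Suppose $\dim W\le(1+\varepsilon)\log_2K$. For large $d$ this is at most $(1-\varepsilon)d$. Every rank $j$ subgroup of $\Lambda\cap W$ then has covolume at least $\ell^j$, where $\ell=(d/C_1)^{\varepsilon/2}$. Apply the second result to $\ell^{-1}(\Lambda\cap W)$. The number of vectors in $\Lambda\cap W$ of length at most $2\varrho$ is at most
$$\tfrac32\exp(4\pi t^2\varrho^2/\ell^2)=e^{o(d)}.$$
Thus every coset of $W$ contains at most $e^{o(d)}$ points of $A$, and for large $d$,
$$|A/W|\ge R^de^{-o(d)}\ge K^{\log_2R}.$$
Since $R=(c_0/\varepsilon)^{1/2}$, this proves (b). ∎

## 6. Discrete Brunn–Minkowski inequalities

**Proof of Corollary 3(a),(b).** For (a), let $K=|A+B|/\sqrt{|A||B|}$. Unless both sets are singletons, the inequality $|A+B|\ge|A|+|B|-1$ gives $K\ge\sqrt2$. Theorem 1 and sparseness then give
$$\log(|A||B|)\le O_\varepsilon(\log K)+2(1+\varepsilon)\log_2K\cdot\log m.$$
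As $\varepsilon$ is arbitrary, (a) follows.

For (b), assume $|V|>1$ and let $K=|A+B+V|/\sqrt{|A||B|}\ge\sqrt2$. Apply Theorem 1 to $A$ and $B+V$. Since $|V/W|\le|(B+V)/W|$,
$$\log|V|\le O_\varepsilon(\log K)+(1+\varepsilon)\log_2K\cdot\log m.\qquad∎$$

For Theorem 2, we transfer the continuous inequality at the scale supplied by Proposition 10. Write $h$ for differential entropy, and put $\beta(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$.

**Lemma 12.** *Let $X,Y$ be uniform on $A,B\subset\mathbb R^k$, and let $G$ be an independent standard Gaussian. Let $j_A,j_B$ be the Fisher informations of $X+G$ and $Y+G$. For $0<\lambda<1$ and $s\ge1$,*
$$\log|A+B|\ge\lambda\log|A|+(1-\lambda)\log|B|+k\beta(\lambda)-\frac{2k}{\sqrt s}-s(j_A+j_B).$$

*Proof.* Let $\tilde X=X+\sqrt s\,G$, with density $f$. Let $\tilde Y=Y+G'$, where $G'$ is a standard Gaussian independent of $Y$. Couple $\tilde X$ and $\tilde Y$ by the Knothe map. Its Jacobian matrix is triangular, with positive diagonal entries $t_i$. Put $Z=\tilde X+\tilde Y$. Change of variables and the inequality $\log(1+t)\ge(1-\lambda)\log t+\beta(\lambda)$ give
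$$h(Z)-h(\tilde X)=\mathbb E\sum_i\log(1+t_i)\ge(1-\lambda)\big(h(\tilde Y)-h(\tilde X)\big)+k\beta(\lambda).$$

Let $u$ be the convolution of counting measure on $A+B$ with the density of $\sqrt s\,G$. Then $\int u=|A+B|$, so Jensen's inequality gives
$$\log|A+B|\ge h(Z)+\mathbb E\log u(Z).$$
Since $A+Y\subset A+B$, we have $u(Z)\ge|A|f(\tilde X+G')$.

The function $\log f(x)+|x|^2/(2s)$ is convex, and $\mathbb E|\nabla\log f(\tilde X)|^2\le k/s$. By Cauchy–Schwarz,
$$\mathbb E\log f(\tilde X+G')\ge-h(\tilde X)-\frac k{\sqrt s}-\frac k{2s}.$$
Together these estimates give
$$\log|A+B|\ge\log|A|+(1-\lambda)\big[h(Y+G)-h(X+\sqrt sG)\big]+k\beta(\lambda)-\frac{2k}{\sqrt s}.$$
Exchange $(A,\lambda)$ with $(B,1-\lambda)$, and average the two inequalities with weights $\lambda$ and $1-\lambda$. To finish, de Bruijn's identity gives $h(X+\sqrt sG)-h(X+G)\le sj_A/2$, and likewise for $Y$. ∎

**Proof of Theorem 2.** Assume $\varepsilon<1$ and $m\ge2$, and suppose that the conclusion fails. Let
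$$\lambda=\frac{|A|^{1/d}}{|A|^{1/d}+|B|^{1/d}}.$$
Since $|A+B|\ge\max(|A|,|B|)$, we have $\varepsilon<\lambda<1-\varepsilon$. Thus $K=|A+B|/\sqrt{|A||B|}\le\varepsilon^{-d}$.

Let $X,Y$ be independent and uniform on $A,B$, so that $0<\sigma\le\log K$. Apply Proposition 10 with the constant function $\eta=(\varepsilon/5)^3$, and put $k=\dim W$. By (7),
$$m^{d-k}\le|B/W|\le K^{2+27/\eta}.$$
If $m$ is large enough in terms of $\varepsilon$ alone, then $d-k\le\eta d$.

Let $A_X=A\cap(X+W)$ and $B_Y=B\cap(Y+W)$. Counting $A+B$ coset by coset and using Jensen's inequality,
$$\log|A+B|\ge H\big((X+Y)/W\big)+\mathbb E\log|A_X+B_Y|.$$
The first term is at least $\lambda H(X/W)+(1-\lambda)H(Y/W)$. Also $H(X/W)+\mathbb E\log|A_X|=\log|A|$, and similarly for $B$.

Apply Lemma 12 to $A_X,B_Y$, translated into $W$, with the inner product given by $Q$ and with $s=\eta^{-2/3}$. We have
$$\mathbb E(j_{A_X}+j_{B_Y})=2\operatorname{tr}J(Q)\le2\eta k.$$
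Therefore
$$\begin{aligned}\log|A+B|&\ge\lambda\log|A|+(1-\lambda)\log|B|+d\beta(\lambda)-5\eta^{1/3}d\\&=d\log\big(|A|^{1/d}+|B|^{1/d}\big)-\varepsilon d.\end{aligned}$$
Since $e^{-\varepsilon}\ge1-\varepsilon$, this is a contradiction. ∎
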